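\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\FF}{\mathbb{F}}
\DeclareMathOperator{\ext}{Ext}
\DeclareMathOperator{\coker}{coker}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{conventions}{Conventions}
\numberwithin{equation}{section}

\title[The self map $v_3^5$]{The self map $v_3^5$ of the Smith-Toda complex $V(2)$ and the $\gamma$-family at the prime $5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
At the prime $5$, multiplication by $v_3$ is not realized on the Smith-Toda complex $V(2)$. We realize $v_3^5$, and show that no smaller positive power can be realized. Consequently $\gamma_t$ detects a non-zero element of the $5$-primary stable stems whenever $t\equiv 0,1,2 \pmod 5$.
\end{abstract}

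\maketitle
\tableofcontents

\section{Introduction and statement of results}

Write $V(0)$ for the mod $5$ Moore spectrum. Coning off $v_1$ and then $v_2$ produces the Smith-Toda complexes $V(1)$ and $V(2)$ \cite{Smith,Toda}. The latter has type $3$, and $BP_*V(2)=BP_*/(5,v_1,v_2)$. At primes $p\ge 7$, Toda found a self map $v_3$ of $V(2)$, whose iterates define the $\gamma$-family. At the prime $5$, Ravenel showed that there is no such map. Some power of $v_3$ is realized, by the periodicity theorem \cite{HS}, but that theorem does not say which. We find the least one.

\begin{thm}\label{mainthm}
At the prime $5$ there is a map
$$ v_3^5:\Sigma^{1240}V(2)\rightarrow V(2) $$
inducing multiplication by $v_3^5$ on $BP$-homology. No map $\Sigma^nV(2)\to V(2)$ with $0<n<1240$ is a $K(3)$-equivalence.
\end{thm}

The method comes from the construction of $v_2^9$ on $V(1)$ at the prime $3$ by Behrens and Pemmaraju \cite{BP}. Their complex, like ours, is not a ring spectrum. Their idea is that the failure is small enough to be written down. It leads to a Leibniz rule with a correction term, and it leaves a single obstruction to extending a homotopy class to a self map. We carry this out one height higher, in the Adams-Novikov spectral sequence (ANSS). A new difficulty is that the correction must be followed across two successive differentials. We express it by iterated commutators with $v_3$, and bound these by treating operations on $V(2)$ as differential operators.

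Section~\ref{sec:E2} contains the input from $\ext$. The relevant stems lie beyond Ravenel's tables, but nearly all the groups we need are periodic under multiplication by $b_0$, and can be computed by hand.

In Section~\ref{sec:obstruction} we examine $V(2)\wedge V(2)$ and isolate the obstruction to extending a homotopy class over $V(2)$. The product rule is the subject of Section~\ref{sec:product}.

Section~\ref{sec:cycle} shows that $v_3^5$ survives in the ANSS for $V(2)$, and Section~\ref{sec:extend} shows that its obstruction vanishes. Smaller powers are excluded in Section~\ref{sec:minimal}.

The cofiber of the map in Theorem~\ref{mainthm} is a $16$-cell complex of type $4$, realizing $BP_*/(5,v_1,v_2,v_3^5)$. The iterates of the map give the following families.

\begin{cor}\label{cor:gammas}
Let $t>0$ with $t\equiv 0,1,2\pmod 5$. Then $\gamma_t$ is a permanent cycle in the $5$-primary ANSS for the sphere, and it detects a non-zero element of $\pi_{248t-59}(S^0)$.
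\end{cor}

\begin{proof}
Let $\rho:V(2)\to S^{59}$ be the pinch map. It is detected by the composite $\bar\rho$ of the three connecting homomorphisms, so that $\gamma_t=\bar\rho\,v_3^t$. Lemma~\ref{lem:v3} provides maps
$$ v_3:S^{248}\to V(2),\qquad v_3^*:\Sigma^{189}V(2)\to S^0 $$
detected by $v_3$ and by $\bar\rho\circ v_3$. Composition is detected by the Yoneda product, so the following composites are detected by the classes on the left.
\begin{align*}
\gamma_{5m}&: S^{1240m}\hookrightarrow\Sigma^{1240m}V(2)\xrightarrow{v_3^{5m}}V(2)\xrightarrow{\rho}S^{59}\\
\gamma_{5m+1}&: S^{1240m+248}\xrightarrow{v_3}\Sigma^{1240m}V(2)\xrightarrow{v_3^{5m}}V(2)\xrightarrow{\rho}S^{59}\\
\gamma_{5m+2}&: S^{1240m+248}\xrightarrow{v_3}\Sigma^{1240m}V(2)\xrightarrow{v_3^{5m}}V(2)\xrightarrow{v_3^*}S^{-189}
\end{align*}
At every odd prime, $\gamma_t$ is non-zero in the $E_2$ term for all $t>0$ \cite[Thm.~2.7]{MRW}. It has filtration $3$, and differentials have length at least $9$, so it is not a boundary.
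\end{proof}

The corollary cannot hold for every $t$, because $\gamma_3$ supports a differential. Ravenel's computation of the first thousand stems \cite[Ch.~7]{Ravenel} covers $t\le 4$. As far as we know, no explicit infinite set of $\gamma_t$ was previously known to survive at the prime $5$. We do not decide the cases $t\equiv 3,4\pmod 5$ with $t\ge 8$.

The closest results, besides \cite{BP}, are the height $2$ self maps of \cite{BHHM} and \cite{BS}. Nave \cite{Nave} extended Ravenel's non-existence theorem to larger primes. The recent constructions of higher Smith-Toda complexes \cite{Angeltveit,OpenAI} also concern larger primes. The use of commutators to improve a self map by passing to its $p$-th power is standard, and is found for instance in \cite{HS}.

We use two facts about the $5$-primary sphere. The first is Toda's differential \cite{TodaRel}, \cite[4.4.22]{Ravenel},
\begin{equation}\label{eq:toda}
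d_9(\beta_{5/5})\doteq\alpha_1\beta_1^5 .
\end{equation}
The second is part of \cite[Thm.~7.6.1]{Ravenel}:
\begin{equation}\label{eq:ravenel}
\beta_1^{18}=0\text{ in }\pi_*(S^0),\quad\text{and }V(3)\text{ does not exist.}
\end{equation}

\begin{conventions}
Everything is localized at $5$. We put $V=V(2)$, $N=BP_*V$ and $\Gamma=BP_*BP$, and we write $\ext(V)$ for $\ext_\Gamma(BP_*,N)$. The inclusion of the bottom cell of $V$ is $\iota$. The symbol $\doteq$ means equality up to a unit of $\FF_5$.

All internal degrees are multiples of $8$, and \emph{we divide them by $8$}. Thus bidegree $(s,d)$ lies in filtration $s$ and stem $8d-s$. The classes $v_1,v_2,v_3,v_4$ have $d=1,6,31,156$. The only differentials are the $d_{8k+1}$, which map $(s,d)$ to $(s+8k+1,d+k)$.
\end{conventions}

\section{Calculation of the Adams-Novikov $E_2$ term}\label{sec:E2}

Let $P=\FF_5[t_1,t_2,\dots]$, with $\Delta t_n=\sum t_i\otimes t_{n-i}^{5^i}$. In degrees $d<156$ we have $\Gamma/(5,v_1,v_2)=P[v_3]$ as Hopf algebras over $\FF_5[v_3]$. Hence
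\begin{equation}\label{eq:split}
\ext(V)=H^*(P)[v_3]\qquad (d<156).
\end{equation}
In the same way $\ext_\Gamma(BP_*,N/v_3)=H^*(P)[v_4]$ for $d<781$, and $\ext(V)$ is obtained from this by the $v_3$-Bockstein spectral sequence. In all degrees, $\ext(V)$ is a subquotient of $H^*(P)[v_3,v_4,\dots]$.

The May spectral sequence for $H^*(P)$ starts from $E[h_{i,j}]\otimes\FF_5[b_{i,j}]$. Up to sign, $d_1h_{n,j}=\sum h_{i,j}h_{n-i,i+j}$, and $b_{2,0}$ supports a later differential with target $h_{1,1}b_{1,1}-h_{1,2}b_{1,0}$ \cite[Ch.~3--4]{Ravenel}. As usual $h_j=h_{1,j}$ and $b_j=b_{1,j}$. The classes $\alpha_1$, $\beta_1$, $\beta_{5/5}$ act on $\ext(V)$ as unit multiples of $h_0$, $b_0$, $b_1$ \cite[Thm.~9.4]{MRW}.

The \emph{type} of a bidegree $(s,d)$ is the pair $[c,e]$, where $c\in\{0,\dots,4\}$ is the residue of $d$ modulo $5$ and
$$ e=2\lfloor d/5\rfloor-s $$
is the \emph{excess}. Multiplication by $b_0$ preserves the type. Nine May generators have excess less than $48$.
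$$
\begin{array}{c|ccccccccc}
 &h_{1,0}&h_{2,0}&h_{3,0}&h_{1,1}&h_{2,1}&h_{1,2}&b_{1,0}&b_{1,1}&b_{2,0}\\ \hline
d&1&6&31&5&30&25&5&25&30\\
e&-1&1&11&1&11&9&0&8&10
\end{array}
$$
Excess is superadditive, so a monomial of excess at most $46$ involves only these nine. On such monomials excess is additive, and $c$ counts the factors $h_{i,0}$. In particular $H^{s,d}(P)=0$ if $e<-1$, or if $c=4$ and $e\le 46$.

Call $(s,d)$ \emph{stable} if $e\le 45$ and either $4s-e>8$, or $c=0$ and $4s-e>0$.

\begin{lem}\label{lem:stable}
In a stable bidegree, $H^*(P)\to b_0^{-1}H^*(P)$ is an isomorphism.
\end{lem}

\begin{proof}
Let $C$ be the cone of multiplication by $b_0$ on the cobar complex. There is an exact sequence
\begin{equation}\label{eq:cone}
H^{s+1,d+5}(C)\to H^{s,d}(P)\xrightarrow{b_0}H^{s+2,d+5}(P)\to H^{s+2,d+5}(C).
\end{equation}
The May $E_1$ term of $C$ is spanned by the monomials not involving $b_{1,0}$. The quantity $4s-e$ takes the values $5,3,3$ on $h_{1,0},h_{2,0},h_{1,1}$, and is at most $0$ on the other five generators available. On a monomial it is therefore at most $11$, and at most $3$ if $c=0$. In the two outer groups it equals $4s-e+3$ and $4s-e+8$, so both vanish. Since $(s+2,d+5)$ is again stable, we may iterate.
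\end{proof}

The next calculation is in the spirit of \cite[Ch.~7]{Ravenel} and \cite{Belmont}. Put $u=h_{1,1}h_{3,0}+h_{2,1}h_{2,0}$.

\begin{prop}\label{prop:table}
There is a multiplicative spectral sequence converging to $b_0^{-1}H^*(P)$ whose $E_2$ term, in excess at most $45$, is free over $\FF_5[b_0^{\pm1},b_1]$ on the classes below. The excess of each class is given in parentheses.
$$
\begin{array}{c|l}
\hline
c&\text{Generators}\\ \hline\hline
0&1\ (0),\quad h_{1,1}\ (1),\quad h_{2,1}\ (11),\quad h_{1,1}h_{2,1}\ (12)\\ \hline
1&h_{1,0}\ (-1),\quad h_{1,1}h_{2,0}\ (2),\quad u\ (12),\quad h_{1,1}h_{2,1}h_{2,0}\ (13),\\
 &h_{2,1}h_{3,0}\ (22),\quad h_{1,1}h_{2,1}h_{3,0}\ (23)\\ \hline
2&h_{1,0}h_{2,0}\ (0),\quad h_{1,0}h_{1,1}h_{2,0}\ (1),\quad h_{1,0}h_{3,0}\ (10),\quad h_{1,0}u\ (11),\\
 &h_{1,0}h_{2,1}h_{3,0}\ (21),\quad h_{1,1}h_{2,1}h_{2,0}h_{3,0}\ (24)\\ \hline
3&h_{1,0}h_{2,0}h_{3,0}\cdot\{1,\ h_{1,1},\ h_{2,1},\ h_{1,1}h_{2,1}\}\ (11,12,22,23)\\ \hline
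\end{array}
$$
Differentials preserve $c$ and lower the excess by one.
\end{prop}

\begin{proof}
Let $Q=\FF_5[t_i^5]\subset P$. The quotient $P/\!/Q$ is primitively generated, with cohomology $E[h_{i,0}]\otimes\FF_5[b_{i,0}]$. The coaction of $Q$ is
$$ h_{n,0}\mapsto\sum_{i=1}^n h_{i,0}\otimes t_{n-i}^{5^i},\qquad b_{n,0}\mapsto\sum_{i=1}^n b_{i,0}\otimes t_{n-i}^{5^{i+1}}. $$
Invert $b_0$ in the Cartan-Eilenberg spectral sequence
$$ H^*(Q;H^*(P/\!/Q))\Rightarrow H^*(P). $$
Classes in $H^i(Q;H^*(P/\!/Q))$ have excess at least $i-1$. Only finitely many filtrations occur in each type, so the localized spectral sequence converges.

Sending $t_n^{25}$ to $b_{n+1,0}/b_{1,0}$ identifies $b_0^{-1}\FF_5[b_{i,0}]$ with $\FF_5[b_0^{\pm1}]\otimes\FF_5[t_i^{25}]$ as comodule algebras. By change of rings the localized $E_2$ term is
$$ \FF_5[b_0^{\pm1}]\otimes H^*(\bar Q;E[h_{i,0}]),\qquad \bar Q=Q/(t_i^{25}). $$
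Here $\bar Q$ is primitively generated, with cohomology $E[h_{i,1}]\otimes\FF_5[b_{i,1}]$. For $n\ge2$ the coaction is $h_{n,0}\mapsto h_{n,0}\otimes1+h_{1,0}\otimes t_{n-1}^5$.

The multiples of $h_{1,0}$ form a trivial subcomodule with trivial quotient. The resulting long exact sequence gives
$$ H^*(\bar Q;E[h_{i,0}])\cong\ker\sigma\oplus h_{1,0}\coker\sigma, $$
where $\sigma$ is the even $H^*(\bar Q)$-linear derivation with $\sigma h_{n,0}=h_{n-1,1}$ for $n\ge 2$. In our range it suffices to compute $\sigma$ on $E[h_{2,0},h_{3,0},h_{1,1},h_{2,1}]$. Its Jordan blocks in exterior degrees $0,\dots,4$ have sizes
$$ (1),\quad(2,2),\quad(3,1,1,1),\quad(2,2),\quad(1). $$
The block of size $3$ is generated by $h_{2,0}h_{3,0}$, and those of size $1$ in degree $2$ by $h_{1,1}h_{2,0}$, $u$ and $h_{2,1}h_{3,0}$. The table lists the ten kernel classes and the ten cokernel classes.
\end{proof}

A type $[c,e]$ is \emph{empty} if no entry in row $c$ has excess of the form $e-8i$ with $i\ge0$. Types with $c=4$ are empty. A stable bidegree of empty type has $H^{s,d}(P)=0$.

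By the \emph{types of} $\ext^{s,d}(V)$ we mean the types of the bidegrees $(s,d-31j)$, $j\ge0$, omitting those of excess less than $-1$. These bound the group, because in every case below a multiple of $v_i$ with $i\ge4$ would need a coefficient of excess less than $-1$. Except in Lemma~\ref{lem:8125}, all bidegrees for which we quote a type are stable.

We name four classes. The Massey product $k_0=\langle h_0,h_1,h_1\rangle\in H^{2,11}(P)$ is detected by $\pm h_{1,1}h_{2,0}$. Since $[1,11]$ and $[3,10]$ are empty, Lemma~\ref{lem:stable} gives classes
$$ \kappa\in H^{6,46}(P),\qquad \ell\in H^{5,43}(P) $$
detected by $ub_0^2$ and $h_{1,0}h_{2,0}h_{3,0}b_0$. The fourth is supplied by the next lemma.

\begin{lem}\label{lem:eta}
There is a class $\eta\in H^{3,35}(P)$ with $h_0\eta=k_0b_1$. Moreover $H^*(P)$ vanishes in stable bidegrees of type $[2,17]$.
\end{lem}

\begin{proof}
We have $h_0h_1=h_1^2=h_1h_2=0$ and $h_1b_1=h_2b_0$, with a suitable sign for $b_0$. Choose $\eta$ in the matric Massey product
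$$ \left\langle h_1,\begin{pmatrix}h_1&h_2\end{pmatrix},\begin{pmatrix}b_1\\-b_0\end{pmatrix}\right\rangle . $$
Juggling \cite{May} gives $\pm h_0\eta=k_0b_1+yb_0$ for some $y\in H^{2,31}(P)$. This group is zero. Indeed its May $E_1$ term is spanned by $h_{1,0}h_{2,1}$ and $h_{2,0}h_{1,2}$, one combination of which is $d_1h_{3,0}$, while each of them has non-zero $d_1$. Adjust the sign of $\eta$.

It follows that $h_0k_0b_1=h_0^2\eta=0$. In type $[2,17]$ the table contains only the $b_0$-multiples of $h_0k_0b_1^2$, which proves the second claim.
\end{proof}

\section{The obstruction to a product on $V(2)$}\label{sec:obstruction}

The cells of $V$ lie in dimensions $0,1,9,10,49,50,58,59$. Let $M=V(0)$, and let $\nu:V\to\Sigma^{58}M$ be the projection onto the top two cells.

\begin{lem}\label{lem:low}
For $n\le117$, the group $\pi_n(V)$ vanishes unless $n$ is one of
$$ 0,\ 7,\ 38,\ 39,\ 45,\ 54,\ 76,\ 77,\ 83,\ 86,\ 92,\ 93,\ 114,\ 115. $$
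\end{lem}

\begin{proof}
Below stem $198$ the only generators are $h_{1,0},h_{2,0},h_{1,1},b_{1,0}$. After the May differential $d_1h_{2,0}=\pm h_0h_1$, what remains is free over $\FF_5[b_0]$ on $1$, $h_0$, $h_1$, $h_{1,0}h_{2,0}$, $k_0$, $h_0k_0$. These lie in stems $0,7,39,54,86,93$, and $b_0$ lies in stem $38$.
\end{proof}

\begin{prop}\label{prop:theta}
There is a map $\Theta:\Sigma^{57}V\to V$ such that every $x:S^n\to V$ with $\Theta x=0$ extends to a map $\Sigma^nV\to V$.
\end{prop}

\begin{proof}
The cells of $V\wedge V$ have dimensions in
$$ \{0,1,2\}+\{0,9,18\}+\{0,49,98\}. $$
Let $U$ be the $109$-skeleton, which is the fiber of $\nu\wedge\nu$. We extend the identity of $S^0\wedge V$ over $U$, cell by cell. The obstruction on the $1$-cell is $5\iota=0$. For a cell of dimension $m>1$ it lies in $\pi_{m-1}(V)$, which is zero by Lemma~\ref{lem:low}. We obtain $\mu:U\to V$.

Let $o:\Sigma^{115}M\wedge M\to V$ be the composite of $\mu$ with the attaching map of the remaining cells. Let $\omega:\Sigma^{115}M\to V$ be the restriction of $o$ to $\Sigma^{115}S^0\wedge M$. Because $\pi_{116}(V)=\pi_{117}(V)=0$, this restriction determines $o$. Noting that $M\wedge V\subset U$, we conclude that
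$$ o=\mu\circ(1_M\wedge\omega). $$
Define $\Theta=\omega\nu$.

Let $V'$ be the fiber of $\nu$. Then $V'\wedge V\subset U$, and $\mu(1\wedge x)$ extends $x$ over $\Sigma^nV'$. The obstruction to extending this map over $\Sigma^nV$ is, up to sign,
$$ o\circ(1_M\wedge\nu x)=\mu\circ(1_M\wedge\Theta x). $$
It vanishes when $\Theta x$ does.
\end{proof}

On the bottom cell, $\omega$ is a multiple of the class detected by $h_1b_0^2$. This class takes over the role that $\beta_1$ has in \cite{BP}.

\section{The product rule}\label{sec:product}

We need groups which record several consecutive filtrations of the ANSS, and in which maps can be composed. These are supplied by $BP$-synthetic spectra \cite{Pstragowski}, \cite[App.~A]{BHS}.

Let $X,Y\in\{S^0,V\}$. Let $G_m^{s,d}(X,Y)$ be the bigraded group of maps from the synthetic analogue of $X$ to that of $Y$, reduced modulo $\tau^{8m}$. For $m=\infty$ we do not reduce. By sparseness and \cite[Lemma~4.56]{Pstragowski}, the indexing can be chosen so that
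$$ G_1^{s,d}(X,Y)=\ext_\Gamma^{s,d}(BP_*X,BP_*Y). $$
With $\lambda=\tau^8$ there are long exact sequences
\begin{equation}\label{eq:les}
G_m^{s+8l,d+l}\xrightarrow{\lambda^l}G_{l+m}^{s,d}\longrightarrow G_l^{s,d}\xrightarrow{\ \partial\ }G_m^{s+8l+1,d+l}.
\end{equation}
For $l=m=1$ the boundary map is $d_9$.

The spectra are $BP$-nilpotent complete, so $G_\infty=\lim G_m$. Inverting $\tau$ gives a map $G_\infty^{s,d}\to[X,Y]_{8d-s}$. By sparseness it is onto for $0\le s\le7$. For $X=S^0$ its image consists of the classes of Adams-Novikov filtration at least $s$.

Put
$$ R_m=G_m(V,V),\qquad W_m=G_m(S^0,V). $$
The cofiber $C$ of $\tau^r$ is a commutative algebra, coming from the corresponding algebra in filtered spectra \cite[App.~C]{BHS2}. So $R_m$ is a ring under composition, and $W_m$ is a module over it.

The boundary map $\partial:R_m\to R_m$ is a derivation. This is a statement about $C$, which may be checked in filtered spectra. The two sides of the Leibniz formula are maps from $C\otimes C$ to a shift of $\Sigma C$. This target vanishes in the filtrations of the bottom and top cells of $C\otimes C$. Such maps are therefore determined by their restrictions to $C\otimes1$ and $1\otimes C$, and there the two sides agree.

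The ring $R_1=\ext_\Gamma(N,N)$ is not commutative. To control it we use the spectral sequence
\begin{equation}\label{eq:local}
\ext^i_\Gamma(BP_*,L_j)\Rightarrow\ext^{i+j}_\Gamma(N,N),\qquad L_j=\ext^j_{BP_*}(N,N).
\end{equation}
By the Koszul resolution, $L_*$ is an exterior algebra over $N$ on generators of degrees $0,-1,-6$. The spectral sequence defines a multiplicative filtration
$$ 0=F_{-1}\subset F_0\subset F_1\subset F_2\subset F_3=R_1, $$
which one should think of as the order of a differential operator. Filter $L_j$ by the degrees of its generators. We see that $F_j/F_{j-1}$ vanishes in bidegree $(s,d)$ provided that
\begin{equation}\label{eq:order}
\ext^{s-j,d+a}(V)=0\text{ for all }a\in A_j,
\end{equation}
where
$$ A_0=\{0\},\quad A_1=\{0,1,6\},\quad A_2=\{1,6,7\},\quad A_3=\{7\}. $$
Composition with $v_3$ on either side acts on $L_j$ as scalar multiplication by $v_3$. The commutator with $v_3$ therefore carries $F_j$ into $F_{j-1}$.

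\begin{lem}\label{lem:v}
The class $v_3\in R_1^{0,31}$ lifts to an element $v\in R_2^{0,31}$, and $5=0$ in $R_2$.
\end{lem}

\begin{proof}
For $R_1^{9,32}$, the groups in (\ref{eq:order}) have the types $[2,3]$, $[2,4]$, $[3,e]$ with $4\le e\le7$, and $[4,e]$. All are empty, so $v_3$ lifts. For $R_1^{8,1}$ every excess is less than $-1$. Hence $R_2^{0,0}$ embeds in $R_1^{0,0}=\FF_5$.
\end{proof}

Fix such a $v$, and write $Dy=yv-vy$ for $y$ in $R_2$ or $R_1$. The element $\partial v$ lies in $R_2^{17,33}$.

\begin{lem}\label{lem:commutator}
If $y$ lies in $R_2^{7,8}$ or in $R_2^{17,33}$, then $D^4y=0$.
\end{lem}

\begin{proof}
The two bidegrees differ by that of $b_0^5$, so they lead to the same types. We write out the first case.

Let $\bar y\in R_1^{7,8}$ be the reduction of $y$. The group $\ext^{4,15}(V)$ has the empty type $[0,2]$, so $\bar y\in F_2$. Hence $D^2\bar y$ lies in the bidegree $(7,70)$ part of $F_0$. The types of $\ext^{7,70}(V)$ are $[0,21]$ and $[4,7]$, which are empty. So $D^2\bar y=0$, and
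$$ D^2y=\lambda y'\quad\text{for some }y'\in R_1^{15,71}. $$
The groups that govern the terms of order $2$ and $3$ in $y'$ are as follows.
$$
\begin{array}{c|c|l}
\hline
j&(s,d)&\text{Types}\\ \hline\hline
2&(13,72)&[2,15],\ [1,3]\\
2&(13,77)&[2,17],\ [1,5]\\
2&(13,78)&[3,17],\ [2,5]\\
3&(12,78)&[3,18],\ [2,6]\\ \hline
\end{array}
$$
The type $[2,17]$ contributes nothing by Lemma~\ref{lem:eta}, and the others are empty. Thus $y'\in F_1$, and $D^4y=\lambda D^2y'=0$.
\end{proof}

\begin{thm}[{\bf Product Rule}]\label{thm:product}
For $t\ge1$, the following formula holds in $R_2$.
$$ \partial(v^t)=tv^{t-1}\partial v+\binom t2v^{t-2}D\partial v+\binom t3v^{t-3}D^2\partial v+\binom t4v^{t-4}D^3\partial v $$
In particular $\partial(v^5)=0$. Furthermore $v^5$ commutes with every element of $R_2^{7,8}$.
\end{thm}

\begin{proof}
Let $L$ be left multiplication by $v$. It commutes with $D$, and right multiplication by $v$ is $L+D$. Since $\partial$ is a derivation and $v$ has even degree,
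$$ \partial(v^t)=\sum_{j=0}^{t-1}L^{t-1-j}(L+D)^j\,\partial v=\sum_{i=1}^t\binom tiL^{t-i}D^{i-1}\partial v. $$
The terms with $i\ge5$ vanish by Lemma~\ref{lem:commutator}. For $t=5$ the other coefficients are multiples of $5$. Finally,
$$ yv^5=(L+D)^5y=v^5y+D^5y, $$
and $D^5y=0$ for $y\in R_2^{7,8}$.
\end{proof}

\section{Proof that $v_3^5$ is a permanent cycle}\label{sec:cycle}

We begin with the two maps used in Corollary~\ref{cor:gammas}.

\begin{lem}\label{lem:v3}
The classes $v_3\in G_1^{0,31}(S^0,V)$ and $\bar\rho\circ v_3\in G_1^{3,24}(V,S^0)$ lift to $G_\infty$.
\end{lem}

\begin{proof}
The obstructions for $v_3$ lie in $\ext^{8k+1,31+k}(V)$ for $k\ge1$. For $k=1$ the type is $[2,3]$, which is empty. For $k\ge2$ the excess is less than $-1$.

The comodule $\ext^j_{BP_*}(N,BP_*)$ is zero for $j\ne3$, and for $j=3$ it is a copy of $N$ generated in degree $-7$. Hence $G_1^{s+3,d-7}(V,S^0)\cong\ext^{s,d}(V)$, and the obstructions for the second class lie in the same zero groups.
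\end{proof}

\begin{prop}\label{prop:cycle}
The element $v^5\iota\in W_2^{0,155}$ lifts to an element $x\in W_\infty^{0,155}$. In particular $v_3^5$ is a permanent cycle in the ANSS for $V$.
\end{prop}

\begin{proof}
By the product rule and (\ref{eq:les}), $v^5$ lifts to $R_4$. So $v^5\iota$ lifts to $W_4$. The obstruction to passing from $W_k$ to $W_{k+1}$ lies in $\ext^{8k+1,155+k}(V)$, in stem $1239$. We tabulate these groups for $k\ge4$. For $k\ge9$ the excess is less than $-1$.
$$
\begin{array}{c|c|l|c}
\hline
k&(s,d)&\text{Types}&\text{Spanned by}\\ \hline\hline
4&(33,159)&[4,29],\ [3,17],\ [2,5]&0\\
5&(41,160)&[0,23],\ [4,9]&0\\
6&(49,161)&[1,15],\ [0,3]&h_0b_1^2b_0^{22}\\
7&(57,162)&[2,7]&0\\
8&(65,163)&[3,-1]&0\\ \hline
\end{array}
$$
Only $k=6$ needs attention. By (\ref{eq:toda}),
$$ d_9(b_1^3b_0^{17})\doteq h_0b_1^2b_0^{22}. $$
Adding a suitable multiple of $\lambda^5b_1^3b_0^{17}$ to a lift in $W_6$ therefore cancels the obstruction. This does not change the reduction to $W_2$.
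\end{proof}

\section{Proof that $v_3^5$ extends over $V(2)$}\label{sec:extend}

Let $x$ be as in Proposition~\ref{prop:cycle}, and use the same letter for its image in $\pi_{1240}(V)$. By Proposition~\ref{prop:theta}, we must show that $\Theta x\in\pi_{1297}(V)$ is zero.

\begin{lem}\label{lem:filtration}
The class $\Theta x$ has Adams-Novikov filtration at least $23$.
\end{lem}

\begin{proof}
Since $57=8\cdot8-7$, the map $\Theta$ lifts to $R_\infty^{7,8}$. By Theorem~\ref{thm:product}, the reduction of $\Theta x$ to $W_2$ is
$$ \Theta v^5\iota=v^5\Theta\iota. $$
The element $\Theta\iota$ lies in $W_2^{7,8}$. This group is zero, because the bidegrees $(7,8)$ and $(15,9)$ have excess less than $-1$. Hence $\Theta x$ is $\lambda^2$ times an element of $W_\infty^{23,165}$.
\end{proof}

The $E_2$ term in stem $1297$ consists of the groups $\ext^{8k-1,162+k}(V)$. Those of filtration at least $23$ are listed next, together with the lemma which disposes of each element. Above filtration $63$ the excess is less than $-1$.
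$$
\begin{array}{c|l|c|c}
\hline
(s,d)&\text{Types}&\text{Spanned by}&\text{Lemma}\\ \hline\hline
(63,170)&[0,5]&0&\\ \hline
(55,169)&[4,11],\ [3,-1]&0&\\ \hline
(47,168)&[3,19],\ [2,7]&\ell b_1b_0^{20}&\ref{lem:target1}\\ \hline
(39,167)&[2,27],\ [1,15],\ [0,3]&h_0\kappa b_1^2b_0^{14}&\ref{lem:target2}\\
&&h_0v_3b_1^2b_0^{17}&\ref{lem:target2}\\ \hline
(31,166)&[1,35],\ [0,23],\ [4,9]&0&\\ \hline
(23,165)&[0,43],\ [4,29],\ [3,17],\ [2,5]&\eta b_1^4b_0^6&\ref{lem:target3}\\ \hline
\end{array}
$$
In the last row, Proposition~\ref{prop:table} shows that the group has dimension at most one. Lemma~\ref{lem:target3} shows that the stated element is non-zero.

\begin{lem}\label{lem:target1}
The element $\ell b_1b_0^{20}$ is a permanent cycle which vanishes in $E_\infty$.
\end{lem}

\begin{proof}
The class $\ell b_1$ has bidegree $(7,68)$. The targets of its $d_9$ and $d_{17}$ have the empty types $[4,10]$ and $[0,4]$. Later targets have excess less than $-1$. So $\ell b_1$ is a permanent cycle, and the lemma follows from $\beta_1^{18}=0$.
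\end{proof}

\begin{lem}\label{lem:target2}
There are differentials
$$ d_9(\kappa b_1^3b_0^9)\doteq h_0\kappa b_1^2b_0^{14},\qquad d_9(v_3b_1^3b_0^{12})\doteq h_0v_3b_1^2b_0^{17}. $$
\end{lem}

\begin{proof}
Both $d_9\kappa$ and $d_9v_3$ lie in groups of the empty type $[2,3]$. Apply (\ref{eq:toda}), using that the ANSS for $V$ is a module over the ANSS for $S^0$.
\end{proof}

\begin{lem}\label{lem:target3}
There is a non-trivial differential
$$ d_9(\eta b_1^4b_0^6)\doteq k_0b_1^4b_0^{11}. $$
\end{lem}

\begin{proof}
Write $d_9b_1=\epsilon h_0b_0^5$, with $\epsilon\ne0$. The class $d_9\eta$ has type $[1,2]$, so it equals $\epsilon'k_0b_0^5$ for some $\epsilon'\in\FF_5$. Also $d_9k_0=0$, its excess being less than $-1$. Applying $d_9$ to the relation $h_0\eta=k_0b_1$ gives
$$ -\epsilon'h_0k_0b_0^5=\epsilon h_0k_0b_0^5. $$
The class $h_0k_0b_0^5$ is non-zero, since it appears in Proposition~\ref{prop:table} and $[2,2]$ is empty. So $\epsilon'=-\epsilon$, and
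$$ d_9(b_1^4\eta)=4\epsilon b_0^5b_1^3h_0\eta-\epsilon k_0b_1^4b_0^5=3\epsilon k_0b_1^4b_0^5. $$
Multiply by $b_0^6$. The result has type $[1,34]$, and $[1,35]$ is empty. It is therefore non-zero in $H^*(P)$, and hence in $\ext(V)$.
\end{proof}

Thus $E_\infty$ vanishes in stem $1297$ from filtration $23$ upward, and $\Theta x=0$. An extension of $x$ over $\Sigma^{1240}V$ induces a $BP_*$-linear endomorphism of $N$ sending $1$ to $v_3^5$. This proves the first assertion of Theorem~\ref{mainthm}.

\section{Proof that no smaller power is a self map}\label{sec:minimal}

A self map of $V$ which is zero on $BP$-homology is nilpotent \cite{HS}. The primitives of $N$ form the ring $\FF_5[v_3]$. So a $K(3)$-equivalence of positive degree less than $1240$ would induce a unit multiple of $v_3^t$, with $1\le t\le4$. We show that these classes do not lift to $R_3$.

Let $\zeta\in R_1^{17,33}$ be the reduction of $\partial v$.

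\begin{lem}\label{lem:zeta}
The element $v_3^3\zeta$ does not lie in $F_1$.
\end{lem}

\begin{proof}
For $k\ge3$, the groups (\ref{eq:order}) for $R_1^{8k+1,31+k}$ all have excess less than $-1$. If $\zeta$ were zero, $v_3$ would therefore lift to $R_\infty$. The cofiber of the resulting map would be a $V(3)$, contrary to (\ref{eq:ravenel}). So $\zeta\ne0$.

Among the groups (\ref{eq:order}) for $R_1^{17,33}$, the only non-zero one is $\ext^{15,40}(V)$, spanned by $h_1b_0^7$. It occurs for $j=2$. Hence $\zeta$ is a non-zero element of $F_2/F_1$.

Composition with $\bar\rho$ gives a map from $\ext_\Gamma(BP_*,N)$ to $\ext_\Gamma(N,N)$ which is onto the row $j=3$ of (\ref{eq:local}). That row therefore supports no differentials, and $F_2/F_1$ embeds in $\ext_\Gamma(BP_*,L_2)$.

The degrees of the generators of $L_2$ differ by less than the degree of $v_3$. They consequently span a $P$-comodule $K$, and as in (\ref{eq:split}) we have
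$$ \ext_\Gamma(BP_*,L_2)=H^*(P;K)[v_3]\qquad(d\le126). $$
Multiplication by $v_3^3$ is thus injective on the group containing $\zeta$.
\end{proof}

\begin{lem}\label{lem:8125}
The group $\ext(V)$ vanishes in the bidegrees
$$ (8,125),\ (7,125),\ (7,126),\ (6,126),\ (6,131),\ (6,132),\ (5,132), $$
and $\ext^{7,131}(V)$ is spanned by $v_3h_2b_1^3$.
\end{lem}

\begin{proof}
By (\ref{eq:split}) we must examine $H^*(P)$ in these eight bidegrees and in those obtained by lowering $d$ by multiples of $31$.

One of them is $(7,95)$. In (\ref{eq:cone}) for this bidegree, the only May monomial for $H^{8,100}(C)$ is $b_{1,1}^4$, which comes from $H^*(P)$. So $b_0$ acts injectively on $H^{7,95}(P)$. Its target is stable, of the empty type $[0,31]$. Hence $H^{7,95}(P)=0$.

For the others we list May monomials. A factor $h_3$ or $b_2$ would leave degree at most $7$ for the remaining factors, which is too little. The table of nine generators then gives exactly five monomials, each alone in its bidegree.
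$$
\begin{array}{c|c}
\hline
(s,d)&\text{Monomial}\\ \hline\hline
(8,125)&h_{1,1}h_{2,1}b_{2,0}^3\\
(6,95)&h_{1,1}h_{2,1}b_{2,0}^2\\
(6,70)&h_{1,1}h_{2,1}b_{2,0}b_{1,0}\\
(7,126)&h_{3,0}h_{1,1}h_{2,1}b_{2,0}^2\\
(7,100)&h_{1,2}b_{1,1}^3\\ \hline
\end{array}
$$
The class $h_{1,1}h_{2,1}$ detects $\langle h_1,h_1,h_2\rangle$. The differential on $b_{2,0}$ sends each of the first three monomials to a non-zero multiple of $h_{1,1}h_{2,1}h_{1,2}b_{1,0}$. These targets cannot have been hit earlier, since each source is alone in its bidegree. The fourth monomial has $d_1=\pm h_{2,0}h_{1,2}h_{1,1}h_{2,1}b_{2,0}^2\ne0$. Only the fifth remains.
\end{proof}

\begin{lem}\label{lem:d9}
The differential $d_9$ carries $R_1^{8,125}$ into $F_1$.
\end{lem}

\begin{proof}
Let $N'=BP_*/(5,v_1)$. Multiplication by $v_2$ on $N'$ gives an exact sequence
$$ \ext_\Gamma^{7,131}(N',N)\to R_1^{8,125}\to\ext_\Gamma^{8,125}(N',N). $$
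Resolve $N'$ using multiplication by $v_1$ and by $5$. The right-hand group is built from the first four groups of Lemma~\ref{lem:8125}, so it vanishes. The next three groups in that lemma show that the left-hand group embeds in $\ext^{7,131}(V)$, by evaluation on $1$.

Let $\delta\in R_1^{1,-6}$ be the $v_2$-Bockstein. It is a permanent cycle, realized by $V\to\Sigma^{49}V(1)\to\Sigma^{49}V$. Since
$$ \eta_R(v_3)\equiv v_3+v_2t_1^{25}-v_2^5t_1\pmod{(5,v_1)}, $$
the element $D\delta$ takes $1$ to $\pm h_2$. It follows that $R_1^{8,125}$ is spanned by $b_1^3v_3(D\delta)\delta$.

Both $v_3$ and $\delta$ are $d_9$-cycles in $R_1$. So (\ref{eq:toda}) gives
$$ d_9\bigl(b_1^3v_3(D\delta)\delta\bigr)\doteq h_0b_0^5b_1^2v_3(D\delta)\delta. $$
This lies in $F_1$, because $\delta\in F_1$ and $D\delta\in F_0$.
\end{proof}

Suppose now that $v_3^t$ lifts to $R_3$, with $1\le t\le4$. The reduction of the lift to $R_2$ has the form $v^t+\lambda y$, and its boundary in $R_1$ is zero. Since $\zeta\in F_2$, the correction terms in the product rule lie in $F_1$. We obtain
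$$ tv_3^{t-1}\zeta+d_9y\in F_1. $$
Multiplying by $v_3^{4-t}$ and applying Lemma~\ref{lem:d9} gives $tv_3^3\zeta\in F_1$. This contradicts Lemma~\ref{lem:zeta}, and finishes the proof of Theorem~\ref{mainthm}.

\end{document}
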